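\documentclass[leqno,12pt]{article}
\usepackage[margin=1.2in]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Had}{\mathcal{H}}
\newcommand{\ip}[1]{\left\langle#1\right\rangle}
\newcommand{\from}{\colon}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\conv}{conv}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{example}[theorem]{Example}

\begin{document}
\title{Undecidability of isometric embedding and worst-case analysis in Hadamard spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Worst-case analysis of first-order methods in Hilbert space reduces to semidefinite programming, because a semidefinite constraint describes the possible squared distances among $n$ points. Describing the corresponding set for Hadamard spaces is a problem of Gromov, solved for $n\le 5$. We show that in general no finite or algorithmic description exists. For $n\ge 51$, the set is not semialgebraic. For some fixed $n$, no algorithm decides whether an $n$-point metric space with integer squared distances embeds isometrically in a Hadamard space. Analogous results hold for other upper curvature bounds. As a consequence, no algorithm decides whether a valid quadratic growth bound for a weighted sum of squared distances on Hadamard spaces is sharp.
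\end{abstract}

\section{Introduction}
Complexity bounds for convex optimization on a {\em Hadamard space} $(X,d)$ rest on one inequality. If $m$ is the midpoint of two points $x,y\in X$, then
\begin{equation}\label{eqn:cn}
d(z,m)^2 ~\le~ \tfrac12 d(z,x)^2+\tfrac12 d(z,y)^2-\tfrac14 d(x,y)^2 \qquad (z\in X).
\end{equation}
Among complete metric spaces, the existence of such midpoints is the definition of a Hadamard space. The class includes Hilbert spaces, hyperbolic spaces, trees and Euclidean buildings \cite{bacak,bridson}.

Goodwin, Lewis, L\'opez-Acedo and Nicolae \cite{glln} asked how much of the classical theory of subgradient methods survives in this setting. Using subgradients built from Busemann functions, they recovered the Euclidean complexity of the stochastic and incremental methods. Related ideas yield accelerated methods \cite{kim} and algorithms on buildings \cite{hirai}. Other Euclidean guarantees fail, already in hyperbolic space \cite{criscitiello,boumal}. Each of these conclusions required its own argument.

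In Hilbert space, much of this work is automatic. A run of an algorithm involves finitely many points, and the update rules, the assumptions and the performance measure can often be expressed linearly in terms of their squared distances and the function values. Matrices of squared Euclidean distances form a linear image of the positive semidefinite cone. The exact worst case is therefore the value of a semidefinite program. This is the method of {\em performance estimation} \cite{drori,taylor}.

To do the same over all Hadamard spaces, we must replace the Euclidean cone by
\[
\Had_n ~=~ \Big\{\big(d(x_i,x_j)^2\big)_{i,j=1}^n : x_1,\dots,x_n \mbox{ lie in some Hadamard space}\Big\}.
\]
For instance, the worst case of the incremental method of \cite{glln} on mean problems is exactly the value of a linear program over $\Had_n$ (Example \ref{ex:pep}). We are led to the following question.
\begin{quote}
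{\em Can we recognize the finite subsets of Hadamard spaces from their distances?}
\end{quote}

This is a well-known problem of Gromov \cite{gromovbook,gromovcat}. For four points, the answer is a two-parameter family of quadratic inequalities \cite{gromovcat,sturm}. Toyoda \cite{toyoda5} proved that the same inequalities settle the case of five points; see also \cite{lebedeva}. They fail to do so for six points, by an example of Lebedeva recorded in \cite{akp}, where further necessary conditions appear. Andoni, Naor and Neiman \cite{ann} observed that $\Had_n$ is determined by the quadratic inequalities valid in all Hadamard spaces, and they exhibited a large explicit family of these. That family also proved insufficient \cite{toyodaann}. To our knowledge, for $n\ge 6$ it was not known whether $\Had_n$ is semialgebraic, or whether membership in it is decidable.

We answer the question in the negative. For $n\ge 51$, the set $\Had_n$ is not semialgebraic (Theorem \ref{thm:tame}). Thus no finite system of polynomial inequalities describes it, even with auxiliary variables and quantified real parameters. In particular, no semidefinite program does. Our main result (Theorem \ref{thm:main}) is that, for some fixed $n$, {\em membership of integer matrices in $\Had_n$ is undecidable}. Both results extend to other upper curvature bounds (Corollary \ref{cor:kappa}). We also deduce that one cannot decide whether the spectral gap of a weighted graph with respect to Hadamard spaces equals a given integer lower bound (Theorem \ref{thm:gap}). In Hilbert space that gap is an eigenvalue.

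The idea is that finitely many distances can impose infinitely many constraints. We prescribe distances that force several flat polytopes to exist, arranged in cycles around a common apex. Travelling around a cycle acts on these polytopes by a linear map of our choice. The squared distance from one further point is convex, and convexity carries upper bounds on it around the cycles, along the whole orbit of a vector. A final distance asserts that this orbit lies in a halfspace. When the assertion is true, we realize all the distances by gluing convex cones.

Several ingredients have precedents. Convex hulls that need infinitely many rounds of geodesics appear in \cite{lubiw}, and cones over graphs with long cycles underlie Goodwin's recent example of a finite set with noncompact closed convex hull \cite{goodwin}. Those results concern hulls in a particular space, whereas we must control every space containing the given points. Kozyakin \cite{kozyakin} used rotations to show that a stability region is not semialgebraic. Our source of undecidability is Mihailova's subgroup \cite{mihailova}, represented by rational orthogonal matrices in the spirit of work on quantum automata \cite{bjkp}.

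Section \ref{sec:prelim} collects the geometric tools. Section \ref{sec:construct} defines our matrices and builds spaces realizing them, and Section \ref{sec:force} shows what every realization must satisfy. We prove the main theorems in Section \ref{sec:main} and treat Alexandrov spaces in Section \ref{sec:alex}. Section \ref{sec:opt} returns to optimization. Three routine proofs are in the appendix.

\section{Geodesic geometry and squared distances}\label{sec:prelim}
Two points $x,y$ in a Hadamard space are joined by a unique geodesic. For $t\in[0,1]$, we write $(1-t)x+ty$ for the point on it at distance $t\,d(x,y)$ from $x$. Local geodesics are geodesics \cite[II.1.4]{bridson}. Products and closed convex subsets of Hadamard spaces are Hadamard spaces. We call a map {\em isometric} if it preserves distances.

We build spaces using Reshetnyak's gluing theorem \cite[II.11.1]{bridson}: if two Hadamard spaces are glued along isometric nonempty closed convex subsets, the result is a Hadamard space, in which both pieces are isometrically embedded.

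For a convex cone $C$ in a Euclidean space, $C^\circ=\{y:\ip{y,x}\le 0 \mbox{ for all } x\in C\}$ is the {\em polar} cone. When $C$ is closed, the projection $P_C$ is characterized by Moreau's decomposition: $x=P_Cx+(x-P_Cx)$ is the unique way to write $x$ as a sum of orthogonal vectors from $C$ and $C^\circ$.

\subsection*{The cone $\Had_n$}
We allow repeated points in the definition of $\Had_n$. Rescaling and taking products shows that $\Had_n$ is a convex cone. Requiring geodesics to extend to rays, as in \cite{glln}, would not change it, since we may attach a line at every point of the space. The cone is closed \cite{ann}, and nonmembership always has a finite certificate. The appendix contains a proof of both facts.

\begin{proposition}[\bf Certificates of nonmembership]\label{prop:re}
The cone $\Had_n$ is closed, and the set of rational matrices outside it is recursively enumerable.
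\end{proposition}

\subsection*{Flat polytopes}
Suppose that $\phi$ maps a convex subset $\Delta$ of Euclidean space isometrically into a Hadamard space $X$. For any point $p'\in X$ and any Euclidean point $p$, inequality \eqref{eqn:cn} shows that
\begin{equation}\label{eqn:convex}
x~\mapsto~ d(p',\phi(x))^2-|p-x|^2 \quad\mbox{is convex on } \Delta.
\end{equation}
A convex function on a polytope that vanishes at the vertices and at one relative interior point vanishes identically. We therefore have the following principle.

\begin{lemma}[\bf Maximum principle]\label{lem:max}
If $\Delta$ is a polytope, and the equation $d(p',\phi(x))=|p-x|$ holds at its vertices and at one point of its relative interior, then it holds throughout $\Delta$.
\end{lemma}

An isometric copy of a finite Euclidean set need not span a flat polytope, as three equidistant points in a tree show. A little symmetry removes the difficulty. We prove the next lemma in the appendix.

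\begin{lemma}[\bf Flat extension]\label{lem:flat}
Let $M$ be a finite subset of Euclidean space. Suppose that $M$ contains points $c$ and $c\pm b_1,\dots,c\pm b_k$, where $b_1,\dots,b_k$ is a basis for the span of $M-c$. Then every isometric map from $M$ into a Hadamard space extends isometrically to $\conv M$.
\end{lemma}

\section{Hadamard spaces from invariant cones}\label{sec:construct}
Our matrices encode the following linear-algebraic data.

\begin{definition}\label{def:pattern}
A {\em pattern} consists of
\begin{enumerate}[label=(\roman*)]
\item Euclidean spaces $F$ and $G$, and linear isometric maps $I_j,J_j\from F\to G$ satisfying $I_jF+J_jF=G$, for $j=1,\dots,m$;
\item a basis $B$ of $F$ consisting of unit vectors, and unit vectors $\xi,y\in F$;
\item a finite, possibly empty, set $N$ of unit vectors in $G$.
\end{enumerate}
The {\em transition maps} of the pattern are $T_j=J_j^\top I_j\from F\to F$.
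\end{definition}

\subsection*{The matrix of a pattern}
Let $\Lambda$ be the graph formed by $m$ hexagons sharing a single vertex $*$. List the vertices of the $j$th hexagon in order as $v_{j,0},\dots,v_{j,6}$, where $v_{j,0}=v_{j,6}=*$. For each $j$, fix a basis $B_j\subseteq I_jB\cup J_jB$ of $G$. To each vertex $v$ we assign a space $F_v$ and two sets of unit vectors in it, called {\em labels}.
\[
\begin{array}{c|c|c|c}
v & F_v & \mbox{inner labels} & \mbox{outer labels}\\ \hline
{*} & F & B\cup\{\xi\} & (-B)\cup\{y\}\\
v_{j,1},\ v_{j,2} & I_jF & I_jB & -I_jB\\
v_{j,3} & G & B_j\cup N & -B_j\\
v_{j,4},\ v_{j,5} & J_jF & J_jB & -J_jB
\end{array}
\]
We assume that no label at a vertex is both inner and outer, as will be the case in our applications.

Set $\eta=17/144$. All that matters is that $0<\eta\le 1/8$ and that $\sqrt{1+\eta^2}=145/144$ is rational. The {\em marked points over $v$} are the following elements of $\R\times F_v$:
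\[
(1,0),\qquad (2,0),\qquad (1,\eta b)\quad\mbox{for each label $b$ at $v$}.
\]
Those arising from outer labels are {\em outer}, and all the others are {\em inner}.

We compare points over nearby vertices using {\em charts}. Consider a vertex $v$ with distinct neighbors $u$ and $w$. Choose unit vectors $e_u,e_v,e_w\in\R^2$ satisfying
\begin{equation}\label{eqn:unfold}
\ip{e_u,e_v}=\ip{e_v,e_w}=\tfrac14,\qquad e_u+e_w=\tfrac12e_v.
\end{equation}
If $v=v_{j,i}$ with $1\le i\le5$, we regard $F_u,F_v,F_w$ as subspaces of $E=G$, identifying $F$ with $I_jF$ at $v_{j,0}$ and with $J_jF$ at $v_{j,6}$. If $v=*$, we use the same maps to identify $F_u$ and $F_w$ with $E=F$. The chart for $(u,v,w)$ places a point $(r,x)$ over $u$ at $(re_u,x)\in\R^2\times E$, and similarly for $v$ and $w$. Two points whose vertices are at most two edges apart appear together in some chart, and their Euclidean distance does not depend on the choice of chart.

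The {\em matrix $D$ of the pattern} is indexed by the marked points and two more symbols, $o$ and $z$. It is symmetric with zero diagonal. We set $D(o,z)=1$ and, for marked points $p$ and $p'$,
\begin{align*}
D(o,p)&=|p|^2,\\
D(p,p')&=\begin{cases}
|p-p'|^2 \mbox{ in a chart}, & \mbox{if their vertices are at most two edges apart},\\
(|p|+|p'|)^2, & \mbox{otherwise},
\end{cases}\\
D(z,p)&=\begin{cases}
|p|^2+1, & \mbox{if $p$ is inner},\\
|p|^2+1+2\eta, & \mbox{if $p$ is outer}.
\end{cases}
\end{align*}
We denote its order by $n$. If the pattern has rational coordinates in orthonormal bases, then $D$ is rational, because every marked point has rational norm.

\subsection*{Gluing wedges}
We first realize the distances that do not involve $z$. Take unit vectors $e,e'\in\R^2$ with $\ip{e,e'}=1/4$. A {\em wedge} is a copy of the closed convex cone
\[
W=\big\{(\alpha e+\beta e',x)\in\R^2\times G : \alpha,\beta\ge0,\ |x|\le\tfrac12(\alpha+\beta)\big\}.
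\]
Its two {\em faces}, where $\beta=0$ and where $\alpha=0$, are copies of
\[
R(G)=\{(r,x)\in\R\times G:|x|\le r/2\}.
\]
Assign a wedge to each edge of $\Lambda$, with one face over each endpoint. Over each vertex $v\ne*$, identify the two faces by the identity map. Over $*$, take one copy of $R(F)$, which we call the {\em hub}. For every $j$, identify the point $(r,x)$ of the hub with $(r,I_jx)$ in the face over $v_{j,0}$, and with $(r,J_jx)$ in the face over $v_{j,6}$.

Let $X$ be the resulting space. The distance between two points is the infimum of $\sum_i|p_i-p_{i+1}|$ over all finite strings joining them in which consecutive points share a wedge. The wedges have a common apex $o$, and the norm $|p|$ is well defined on $X$ and equals $d(o,p)$. We regard the marked points over $v$ as points of the face over $v$, or of the hub if $v=*$.

\begin{lemma}[\bf The wedge space]\label{lem:wedge}
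The space $X$ is a Hadamard space in which each wedge is isometrically embedded. The squared distances among $o$ and the marked points are those given by $D$.
\end{lemma}

\begin{proof}
{\em Step 1: distant vertices.} We claim that points $p,p'$ over vertices at least three edges apart satisfy
\begin{equation}\label{eqn:far}
d(p,p')=|p|+|p'|.
\end{equation}
The string $p,o,p'$ has this length, and no string through $o$ is shorter. Consider a string avoiding $o$. After merging consecutive steps that lie in the same wedge, we may assume that all its points lie over vertices. At least three steps then join opposite faces of a wedge. Nonzero points $a=(\alpha e,x)$ and $a'=(\beta e',x')$ on opposite faces satisfy
\[
\ip{a,a'}\le\tfrac14\alpha\beta+\tfrac14\alpha\beta\le\tfrac12|a||a'|,
\]
so they subtend an angle of at least $\pi/3$ at $o$.

Lay the triangles $o\,p_i\,p_{i+1}$ side by side in the plane, all turning the same way around the origin. The string becomes a polygonal path of the same length that turns through an angle of at least $\pi$. It therefore meets the ray opposite to its starting point, at some distance $r\ge0$ from the origin. Its length is at least $(|p|+r)+(|p'|-r)$, proving \eqref{eqn:far}.

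{\em Step 2: curvature.} Let $X_1$ be the space built in the same way from the hub and the first three wedges of each hexagon. Let $X_2$ be built from the hub and the last three. Each is obtained by attaching wedges one at a time along closed convex sets, so each is a Hadamard space.

In $X_i$, let $S_i$ be the union of the hub and the faces over the vertices $v_{j,3}$. The argument of Step 1 applies to $X_i$, so the geodesic between points in different pieces of $S_i$ runs radially through $o$. Thus $S_i$ is closed and convex, and the natural map $S_1\to S_2$ is an isometry. Gluing along this map produces $X$, so the first assertion follows from the gluing theorem.

{\em Step 3: nearby vertices.} In the chart for $(u,v,w)$, consider the convex cone
\[
\Pi=\big\{(\lambda_ue_u+\lambda_ve_v+\lambda_we_w,\,x)\in\R^2\times E : \lambda\ge0,\ |x|\le\tfrac18(\lambda_u+\lambda_v+\lambda_w)\big\}.
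\]
It contains the marked points over $u$, $v$ and $w$. If $\lambda_u\ge\lambda_w$, then by \eqref{eqn:unfold} the first component equals $\alpha e_u+\beta e_v$, where $\alpha=\lambda_u-\lambda_w$ and $\beta=\lambda_v+\frac12\lambda_w$. We have $\alpha+\beta\ge\frac14(\lambda_u+\lambda_v+\lambda_w)$, so the point belongs to the wedge of the edge $uv$. If $\lambda_w\ge\lambda_u$, it belongs to the wedge of $vw$. We obtain a map $\Pi\to X$, and it suffices to show that this map sends segments to geodesics of the same length.

This is clear for a segment lying in one of the two wedges. Any other segment passes from one to the other at a single point $p\ne o$ over $v$. A small ball around $p$ meets only wedges at $v$. Define a map $\Phi$ from the union of these wedges to $\R^2\times E$ as follows. If $v\ne*$, there are just two wedges, and $\Phi$ places them in the chart. If $v=*$, then $\Phi$ sends the planar component to the sector between $e_v$ and $e_u$ for the wedge of $uv$, and to the sector between $e_v$ and $e_w$ for every other wedge. To the component in $G$ it applies $I_j^\top$ on the first wedge of the $j$th hexagon, and $J_j^\top$ on the last.

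In both cases $\Phi$ respects the identifications and is nonexpansive on each wedge, so it is nonexpansive near $p$. It also returns each point of $\Pi$ to its position in the chart. The image of our segment is therefore a local geodesic, and hence a geodesic.
\end{proof}

The last point $z$ can be added whenever a suitable invariant cone exists.

\begin{proposition}[\bf Realizing a pattern]\label{prop:realize}
Suppose that a closed convex cone $C\subseteq F$ has the following properties:
\begin{enumerate}[label=(\roman*)]
\item $C$ contains $B$ and $\xi$, as well as $I_j^\top N$ and $J_j^\top N$ for every $j$;
\item $T_jC\subseteq C$ and $T_j^\top C\subseteq C$ for every $j$;
\item $C^\circ$ contains $-B$ and $y$.
\end{enumerate}
Then $D\in\Had_n$.
\end{proposition}

\begin{proof}
Let $C_j\subseteq G$ be the closed convex cone generated by $I_jC$, $J_jC$ and $N$. By (i) and (ii), both $I_j^\top$ and $J_j^\top$ map $C_j$ into $C$. Hence $I_j$ and $J_j$ map $C^\circ$ into $C_j^\circ$, and Moreau's decomposition gives
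\begin{equation}\label{eqn:commute}
P_{C_j}I_j=I_jP_C,\qquad P_{C_j}J_j=J_jP_C.
\end{equation}
Furthermore, each inner label lies in the relevant cone $C$ or $C_j$, and each outer label lies in its polar.

On the wedges of the $j$th hexagon, define $\rho(a,x)=(a,P_{C_j}x)$. Since $|P_{C_j}x|\le|x|$, this map sends each wedge to itself. By \eqref{eqn:commute} it respects the identifications, so it defines a nonexpansive map $\rho\from X\to X$. Its fixed-point set $Y$ is closed. It is also convex, because $\rho$ must fix the unique geodesic between two fixed points. Glue $Y\times\R_+$ to $X$ along $Y\times\{0\}$, obtaining a Hadamard space $Z$, and set $z=(o,1)$.

For $p\in X$, write $h(p)=|p-\rho(p)|$, computed in any wedge containing $p$. The vectors $\rho(p)$ and $p-\rho(p)$ are orthogonal. We claim
\begin{equation}\label{eqn:zdist}
d(z,p)^2=|\rho(p)|^2+(1+h(p))^2=|p|^2+1+2h(p).
\end{equation}
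The path from $p$ to $z$ through the point $\rho(p)/(1+h(p))\in Y$ has the claimed length. For the reverse inequality, define $\Psi\from Z\to\R^2$ by
\[
\Psi(p)=(|\rho(p)|,h(p))\quad(p\in X),\qquad \Psi(c,\tau)=(|c|,-\tau)\quad\big((c,\tau)\in Y\times\R_+\big).
\]
The two formulas agree on $Y$. Projections onto convex sets are firmly nonexpansive, so on each wedge
\[
|\Psi(p)-\Psi(p')|^2\le|\rho(p)-\rho(p')|^2+|(p-\rho(p))-(p'-\rho(p'))|^2\le|p-p'|^2.
\]
The map $\Psi$ is also nonexpansive on $Y\times\R_+$, and hence on $Z$. Since $\Psi(z)=(0,-1)$, equation \eqref{eqn:zdist} follows.

Finally, $h=0$ at $o$ and at inner points, while $h=\eta$ at outer points. Together with Lemma \ref{lem:wedge}, this shows that $Z$ realizes $D$.
\end{proof}

\section{The geometry of an arbitrary realization}\label{sec:force}
We now argue in the opposite direction. A space realizing $D$ need not resemble $Z$, but we can still extract an invariant cone from it.

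\begin{proposition}[\bf Recovering a cone]\label{prop:force}
If $D\in\Had_n$, then there is a convex cone $K\subseteq F$ with the following properties:
\begin{enumerate}[label=(\roman*)]
\item $\xi\in K$;
\item if $x\in K$ and $x'\in F$, and for some $j$ the vector $J_jx'-I_jx$ is a nonnegative combination (possibly zero) of elements of $N$, then $x'\in K$;
\item $y\in K^\circ$.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix points realizing $D$ in some Hadamard space. For each vertex $v$, let $\Delta_v\subseteq\R\times F_v$ be the convex hull of the marked points over $v$ and the origin, which corresponds to $o$. Lemma \ref{lem:flat} applies with center $c=(1,0)$. Indeed, $(0,0)$ and $(2,0)$ are symmetric about $c$, and the labels include a basis of $F_v$ together with its negative. The realization therefore extends to an isometric map $\phi_v$ on $\Delta_v$. Note that the points $(r,0)$ with $0<r<2$ are interior to $\Delta_v$.

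By \eqref{eqn:convex}, the function
\[
f_v(p)=d(z,\phi_v(p))^2-|p|^2-1\qquad(p\in\Delta_v)
\]
is convex. It vanishes at the origin and at the inner points. Its level set $L_v=\{p\in\Delta_v:f_v(p)\le0\}$ is thus convex and contains $[0,2]\times\{0\}$. Define
\[
K_v=\{x\in F_v:(r,\tau x)\in L_v\mbox{ for some $r$ and some }\tau>0\}.
\]
This is a convex cone containing the inner labels at $v$. Taking convex combinations with points of $[0,2]\times\{0\}$ shows that
\begin{equation}\label{eqn:slide}
x\in K_v,\ 0<r<2\quad\Longrightarrow\quad(r,\tau x)\in L_v\mbox{ for all small }\tau\ge0.
\end{equation}
We take $K=K_*$, so (i) holds.

To prove (ii), consider the chart for $(u,v,w)$, and place $\Delta_u,\Delta_v,\Delta_w$ in it. The maps $\phi_u,\phi_v,\phi_w$ preserve all distances between these polytopes. To see this, apply Lemma \ref{lem:max} twice. It first shows that distances from a marked point of one polytope to all points of another are preserved, and then gives the same conclusion for an arbitrary point of the first.

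Now suppose that $x\in K_u$, and that $x$ also lies in $F_v$ in this chart. By \eqref{eqn:unfold}, the midpoint of $(e_u,\tau x)$ and $(e_w,0)$ is $(\frac14e_v,\frac\tau2x)$. For small $\tau>0$, these three points lie in $\Delta_u$, $\Delta_w$ and $\Delta_v$ respectively, so their images satisfy the same midpoint relation. Inequality \eqref{eqn:cn} and property \eqref{eqn:slide} give
\[
f_v(\tfrac14,\tfrac\tau2x)~\le~\tfrac12f_u(1,\tau x)+\tfrac12f_w(1,0)~\le~0.
\]
Hence $x\in K_v$.

We apply this observation along the $j$th hexagon. If $x\in K$, three steps show $I_jx\in K_{v_{j,3}}$. This convex cone contains $N$, so under the hypothesis of (ii) it contains $J_jx'$. Three more steps show $x'\in K$.

To prove (iii), consider the outer point $p=(1,\eta y)$ over $*$. Its distance from $z$ is $\ell=\sqrt{1+(1+\eta)^2}$. Let $x\in K$, and set $r=1/(1+\eta)$. For small $\tau\ge0$, property \eqref{eqn:slide} and the triangle inequality through the point $\phi_*(r,\tau x)$ give
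\[
\ell~\le~\sqrt{1+r^2+\tau^2|x|^2}+\sqrt{(1-r)^2+|\eta y-\tau x|^2}.
\]
At $\tau=0$, the two terms on the right equal $r\ell$ and $\eta r\ell$, so equality holds. The derivative of the right-hand side at $\tau=0$ is therefore nonnegative. That derivative is $-\ip{y,x}/(r\ell)$, so $\ip{y,x}\le0$.
\end{proof}

\section{Recognizing finite subsets of Hadamard spaces}\label{sec:main}
A single hexagon and a plane rotation already rule out any finite description. Recall that a structure on the real field is {\em o-minimal} if each of its definable subsets of $\R$ is a finite union of points and intervals \cite{dries}. The semialgebraic sets form the basic example.

\begin{theorem}[\bf No finite description]\label{thm:tame}
For $n\ge51$, the cone $\Had_n$ is not semialgebraic. More generally, it is not definable in any o-minimal structure on the real field.
\end{theorem}

\begin{proof}
Given $\theta\in(0,\pi)$, let $F=G=\R\times\R^2$, and let $T$ fix the first coordinate and rotate the other two through the angle $\theta$. Consider the pattern with $m=1$, $I_1=T$, $J_1$ the identity, $N=\emptyset$, and
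\[
\xi=\tfrac1{\sqrt2}(1,1,0),\qquad B=B_1=\{(1,0,0),\ \xi,\ T\xi\}.
\]
Let $y$ be the unit vector in the direction $(-\cos\frac\theta2,\cos\frac\theta2,\sin\frac\theta2)$. There are nine marked points over $*$ and eight over each other vertex, so the matrix $D_\theta$ of this pattern has order $9+40+2=51$.

The number $\ip{y,T^k\xi}$ is a positive multiple of $\cos(k\theta-\frac\theta2)-\cos\frac\theta2$. It is positive exactly when $k\theta$ lies in the interval $(0,\theta)$ modulo $2\pi$.

Suppose that $2\pi/\theta$ is an integer. Let $C$ be the cone generated by the finite set of vectors $T^k\xi$. Then $y\in C^\circ$, and $C$ is invariant under $T$ and $T^\top=T^{-1}$. Summing the generators shows $(1,0,0)\in C$. Any two generators have nonnegative inner product, so $-C\subseteq C^\circ$. By Proposition \ref{prop:realize}, $D_\theta\in\Had_{51}$.

Conversely, if $D_\theta\in\Had_{51}$, then Proposition \ref{prop:force} gives $\ip{y,T^k\xi}\le0$ for all $k\ge0$. Taking $k=\lceil2\pi/\theta\rceil$ shows that $2\pi/\theta$ is an integer.

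The entries of $D_\theta$ are semialgebraic functions of $s=\cos\frac\theta2\in(0,1)$. The preimage of $\Had_{51}$ under this parametrization is the countably infinite set $\{\cos(\pi/k):k\ge3\}$, so $\Had_{51}$ is not definable. For larger $n$, the cone $\Had_{51}$ is a coordinate projection of $\Had_n$.
\end{proof}

\subsection*{An undecidable orbit problem}
We next replace the rotation by a group of orthogonal matrices.

\begin{lemma}[\bf Orthogonal orbits]\label{lem:orbit}
There exist rational orthogonal $8\times8$ matrices $A_1,\dots,A_m$, forming a set closed under inversion, and a unit vector $u\in\Q^8$, with the following property. From any Turing machine we can compute a unit vector $v\in\Q^8$ that lies in the orbit of $u$ under the group generated by these matrices if and only if the machine halts.
\end{lemma}

\begin{proof}
We combine three classical facts. Let $\mathbb F_2$ be the free group on $a,b$. First, by the Novikov--Boone theorem and the Higman--Neumann--Neumann embedding theorem, there is a finitely presented group $\Gamma=\langle a,b\mid r_1,\dots,r_k\rangle$ such that from any Turing machine we can compute a word $g\in\mathbb F_2$ that is trivial in $\Gamma$ if and only if the machine halts \cite[Chapters 11 and 12]{rotman}.

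Second, the subgroup $H$ of $\mathbb F_2\times\mathbb F_2$ generated by $(a,a)$, $(b,b)$ and the pairs $(1,r_i)$ consists exactly of the pairs whose two entries are equal in $\Gamma$ \cite{mihailova}, \cite[Section IV.4]{lyndon}.

Third, rotations of $\R^3$ about two perpendicular axes through a common angle freely generate a free group, provided the cosine of that angle is rational and different from $0,\pm\frac12,\pm1$ \cite{swier}. The unit quaternions $(3+4\mathbf i)/5$ and $(3+4\mathbf j)/5$ induce such rotations, with cosine $-7/25$. They therefore freely generate a copy of $\mathbb F_2$.

Let $\mathbb F_2\times\mathbb F_2$ act on pairs of quaternions by left multiplication. This action on $\R^8$ is by rational orthogonal matrices, and the pair $u=(3/5,4/5)$ has trivial stabilizer. Let the $A_j$ represent the generators of $H$ and their inverses. The vector $v=(1,g)u$ lies in $Hu$ if and only if $(1,g)\in H$, that is, if and only if the machine halts.
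\end{proof}

A closed convex cone cannot distinguish an orbit from its closure. We overcome this with an extra coordinate that shrinks on each trip around a hexagon. It shrinks fast enough that the denominators of the orbit points separate an exact hit from a near miss.

\begin{theorem}[\bf Undecidability of isometric embedding]\label{thm:main}
There is an integer $n_0$ with the following property. From any Turing machine we can compute a symmetric integer matrix $D$ of order $n_0$, with zero diagonal and positive off-diagonal entries, such that
\[
D\in\Had_{n_0}\quad\Longleftrightarrow\quad\mbox{the machine does not halt}.
\]
Consequently, no algorithm decides whether an $n_0$-point metric space with integer squared distances embeds isometrically in a Hadamard space. For each $n\ge n_0$, membership of integer matrices in $\Had_n$ is $\Pi^0_1$-complete.
\end{theorem}

\begin{proof}
Take $A_1,\dots,A_m$, $u$ and $v$ from Lemma \ref{lem:orbit}. Fix a positive integer $q$ such that $qu$ and all the $qA_j$ are integral. Fix positive rationals $\eps,\sigma$ with $\eps^2+\sigma^2=1$ and $\eps\le q^{-2}$. None of these choices depends on the machine.

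Let $r$ be a positive integer with $rv$ integral. Compute a rational $c$ with $0<c\le(rq)^{-2}$ such that $\sqrt{2+c^2}$ is rational. For example, take $c=(2-\tau^2)/(2\tau)$ for a rational $\tau$ slightly below $\sqrt2$.

We define a pattern on $F=\R\times\R^8\times\R$ and $G=F\times\R$ by
\begin{gather*}
I_j(t,x,s)=(t,A_jx,\eps s,\sigma s),\qquad J_j(t,x,s)=(t,x,s,0),\qquad N=\{(0,0,0,-1)\},\\
\xi=\tfrac13(2,2u,1),\qquad y=\frac{(-1,v,c)}{\sqrt{2+c^2}}.
\end{gather*}
The basis $B$ consists of $(1,0,0)$, $\frac15(4,0,-3)$, and the vectors $\frac15(4,3\mathbf e,0)$, where $\mathbf e$ runs through the standard basis of $\R^8$. The matrix $D$ of this pattern is rational, and its order $n_0$ does not depend on the machine. Its off-diagonal entries are positive, since the labels at each vertex are distinct. We may clear denominators, because $\Had_{n_0}$ is a cone.

The transition maps are $T_j(t,x,s)=(t,A_jx,\eps s)$. For a word $w$ of length $k\ge0$ in the letters $1,\dots,m$, denote the corresponding products by $A_w$ and $T_w$. The vectors $A_wu$ exhaust the orbit of $u$, and
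\begin{equation}\label{eqn:test}
3\sqrt{2+c^2}\,\ip{y,T_w\xi}~=~-2+2\ip{v,A_wu}+c\eps^k~=~c\eps^k-|v-A_wu|^2.
\end{equation}

Suppose that the machine does not halt. For every word $w$, the vector $rq^{k+1}(v-A_wu)$ is then integral and nonzero, so
\[
|v-A_wu|^2\ge(rq)^{-2}q^{-2k}\ge c\eps^k.
\]
By \eqref{eqn:test}, $\ip{y,T_w\xi}\le0$. Let $C$ be the closed convex cone generated by all the vectors $T_w\xi$ and the set
\[
C_0=\{(t,x,s):|x|\le t,\ s\le0\}.
\]
We check the hypotheses of Proposition \ref{prop:realize}. The set $C_0$ contains $B$, $I_j^\top N=\{(0,0,-\sigma)\}$ and $J_j^\top N=\{0\}$, so (i) holds. Each $T_j$ preserves $C_0$, and hence $C$. Each $T_j^\top$ is again a transition map, since the $A_j$ are orthogonal and closed under inversion, so (ii) holds. The vector $y$ has nonpositive inner product with all of $C_0$, so $y\in C^\circ$. Every point of $C$ satisfies $|x|\le t$ and $s\le t$, so $-B\subseteq C^\circ$, and (iii) holds. We conclude $D\in\Had_{n_0}$.

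Conversely, suppose $D\in\Had_{n_0}$, and let $K$ be the cone from Proposition \ref{prop:force}. Observe that
\[
J_jT_j(t,x,s)-I_j(t,x,s)=\sigma s\,(0,0,0,-1).
\]
Thus $T_j$ maps each point of $K$ with $s\ge0$ to another such point. By induction, $T_w\xi\in K$ for every word $w$, and so $\ip{y,T_w\xi}\le0$. Equation \eqref{eqn:test} now shows $v\ne A_wu$ for every $w$, so the machine does not halt.

For the remaining assertions, note that the triangle inequalities are decidable and are necessary for membership. An algorithm for metric spaces would therefore decide all our instances. Repeating a point extends the reduction to any $n\ge n_0$, and Proposition \ref{prop:re} places the problem in the class $\Pi^0_1$.
\end{proof}

Before clearing denominators, only one row and column of $D$ depend on the machine, namely those of the label $y$. The problem is thus undecidable even for one-point extensions of a single finite metric space.

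\section{Finite subsets of Alexandrov spaces}\label{sec:alex}
Our construction really concerns the angles at the apex $o$, so the value of the curvature bound is unimportant. After rescaling, it suffices to consider CAT($\kappa$) spaces with $\kappa=\pm1$. In place of squared distances, it is then natural to record $\cos d$ or $\cosh d$ respectively. Let $\Had_n^\kappa$ be the resulting set of matrices, over all $n$-tuples in CAT($\kappa$) spaces with diameter less than $\pi$.

\begin{corollary}[\bf Other curvature bounds]\label{cor:kappa}
Let $\kappa=\pm1$. For $n\ge101$, the set $\Had^\kappa_n$ is not definable in any o-minimal structure on the real field. For $n\ge2n_0-1$, membership of rational matrices in $\Had_n^\kappa$ is undecidable.
\end{corollary}

\begin{proof}
We use two standard results. At any point of a CAT($\kappa$) space, the completed space of directions is CAT(1) and the completed tangent cone is CAT(0) \cite[II.3.19]{bridson}. Conversely, the $\kappa$-cone over a CAT(1) space is CAT($\kappa$) \cite[II.3.14]{bridson}.

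Let $D$ be the matrix of a pattern from the proof of Theorem \ref{thm:tame} or \ref{thm:main}. Write $|z|=1$, and for indices $p,p'\ne o$ define $\omega(p,p')\in[0,\pi]$ by
\[
D(p,p')=|p|^2+|p'|^2-2|p||p'|\cos\omega(p,p').
\]
Choose radii $(r_1,r_2)=(\arcsin\frac35,\arcsin\frac45)$ if $\kappa=1$, and $(r_1,r_2)=(\log2,\log3)$ if $\kappa=-1$. Consider a configuration consisting of $o$ and two points $p_1,p_2$ for each $p\ne o$. We prescribe $d(o,p_i)=r_i$, and define $d(p_i,p'_j)$ by the law of cosines in curvature $\kappa$, with sides $r_i,r_j$ and angle $\omega(p,p')$. The resulting matrix is an affine function, with rational coefficients, of the numbers $\cos\omega(p,p')$. These numbers are rational for the patterns of Theorem \ref{thm:main}. It therefore suffices to show that the configuration embeds in a CAT($\kappa$) space exactly when $D$ is realizable in a Hadamard space.

If $D$ is realizable, then our proofs show that the space $Z$ of Proposition \ref{prop:realize} realizes it. Dilations about $o$ act on $Z$ and scale all distances, so the angles at $o$ equal $\omega(p,p')$. The $\kappa$-cone over the completed space of directions at $o$ then contains the configuration.

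Conversely, suppose that the configuration embeds. Fix $p$ and $p'$, and let $\gamma$ be the unit-speed geodesic from $o$ to $p_2$, so that $\gamma(r_1)=p_1$. The distance $d(p_2',\gamma(t))$ is at most its value in the comparison triangle for $o,p_2,p_2'$, with equality at $t=r_1$. Strict inequality at some $t<r_1$ would give strict inequality at $r_1$, by comparison in the triangle $\gamma(t),p_2,p_2'$. Equality thus holds on $[0,r_1]$. By the first variation formula \cite[II.3.6]{bridson}, the angle at $o$ between $p_2$ and $p_2'$ is $\omega(p,p')$. The vectors of length $|p|$ in the completed tangent cone at $o$ now realize $D$.
\end{proof}

\section{Worst-case analysis for sums of squared distances}\label{sec:opt}
We return to optimization, first making precise the role of $\Had_n$.

\begin{example}[\bf Incremental subgradient steps for the mean]\label{ex:pep}
Consider the objective $f=\sum_{i=1}^m\frac12d(\cdot,a_i)^2$. A Busemann subgradient step \cite{glln} for the $i$th summand, with stepsize $t\in(0,1)$, moves $x$ to $x^+=(1-t)x+ta_i$. This update is equivalent to the two equations
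\[
d(x,x^+)^2=t^2d(x,a_i)^2,\qquad d(x^+,a_i)^2=(1-t)^2d(x,a_i)^2.
\]
Fix a sequence of $k$ indices and stepsizes. We seek the largest value of $f(x^k)-f(x)$ over all Hadamard spaces, all data $x^0,a_1,\dots,a_m$ of diameter at most one, and all comparison points $x$. The objective and constraints are linear in the squared distances, so this is a linear program over $\Had_{m+k+2}$.
\end{example}

Particular programs of this type may well be tractable. Unlike semidefinite programs, however, linear programs over $\Had_n$ admit no general solver. Indeed, for the matrices $D$ of Theorem \ref{thm:main}, the value of
\[
\max\{\tau : \tau D\in\Had_{n_0},\ 0\le\tau\le1\}
\]
is either $0$ or $1$, and no algorithm determines which.

\subsection*{Sharp constants}
The last example relies on equality constraints, but undecidability persists in problems with no constraints at all. For positive weights $w_{kl}$, indexed by $1\le k<l\le n$, let $\lambda(w)$ be the largest constant such that
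\begin{equation}\label{eqn:gap}
\sum_{k<l}w_{kl}\,d(p_k,p_l)^2~\ge~\lambda(w)\sum_{k<l}d(p_k,p_l)^2
\end{equation}
for all points $p_1,\dots,p_n$ in all Hadamard spaces. This is a quadratic growth constant for the convex consensus objective on the left. Up to normalization, it is the nonlinear spectral gap of the weighted graph with respect to the class of Hadamard spaces \cite{gromovcat,mendel}. Its Hilbert space counterpart is the second smallest Laplacian eigenvalue, divided by $n$.

We will assemble instances of \eqref{eqn:gap} from two familiar expressions:
\begin{align*}
\beta_t(a,m,b)&=(1-t)d(a,m)^2+t\,d(m,b)^2-t(1-t)d(a,b)^2\qquad(0<t<1),\\
\Box(a,b,c,e)&=d(a,b)^2+d(b,c)^2+d(c,e)^2+d(e,a)^2-d(a,c)^2-d(b,e)^2.
\end{align*}
Their properties are known (see \cite{berg,sturm}); a proof is in the appendix.

\begin{lemma}[\bf Two equality cases]\label{lem:equality}
In a Hadamard space, $\beta_t$ and $\Box$ are nonnegative. The first vanishes exactly when $m=(1-t)a+tb$. The second vanishes exactly when $a,b,c,e$ are consecutive vertices of an isometrically embedded, possibly degenerate, Euclidean parallelogram.
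\end{lemma}

\begin{theorem}[\bf Undecidability of sharpness]\label{thm:gap}
For some fixed $n$, no algorithm solves the following problem. Given positive integer weights $w_{kl}$ and an integer $M$ that is known to satisfy $\lambda(w)\ge M$, decide whether $\lambda(w)=M$.
\end{theorem}

\begin{proof}
Let $D$ be a matrix from Theorem \ref{thm:main}. We construct a sum $Q$ of expressions $\beta_t$ and $\Box$, with rational parameters $t$, that vanishes on some nonconstant tuple of points in a Hadamard space if and only if $D\in\Had_{n_0}$.

Start with variables $x_i,x_i'$ for $1\le i\le n_0$. For each pair $i<j$, include the term $\Box(x_i,x_j,x_j',x_i')$, and write
\[
P(s,t)=(1-t)\big((1-s)x_i+sx_j\big)+t\big((1-s)x_i'+sx_j'\big).
\]
For rational $s,t\in(0,1)$, we can force a new variable to equal $P(s,t)$, using two auxiliary variables and three terms $\beta$. Let $c=(\frac12,\frac12)$ and $\delta=1/(4+4D_{ij})$. For each of the two choices
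\[
(a,b)=\big(\delta(1,0),\delta(0,1)\big),\qquad(a,b)=\big(\delta(1,1),\delta(1,-D_{ij})\big),
\]
introduce variables for the four points $P(c\pm a)$ and $P(c\pm b)$ in this way. Add one further variable $p$ and the two terms
\begin{equation}\label{eqn:rhombi}
\Box\big(P(c+a),P(c+b),p,P(c-b)\big),\qquad\Box\big(P(c-a),P(c+b),p,P(c-b)\big).
\end{equation}
The total number $n$ of variables depends only on $n_0$.

Suppose $Q=0$, so that every term vanishes. Fix $i<j$. By Lemma \ref{lem:equality}, there is a linear map $L(s,t)=s\mathbf u+t\mathbf h$ into $\R^2$ with $d(P(\zeta),P(\zeta'))=|L(\zeta-\zeta')|$. Here $|\mathbf u|=d(x_i,x_j)$ and $|\mathbf h|=d(x_i,x_i')=d(x_j,x_j')$. In particular, $\mu=|\mathbf h|^2$ is the same for all pairs.

Opposite sides of a parallelogram are equal, so the terms \eqref{eqn:rhombi} give
\[
|L(a+b)|=d(p,P(c+b))=|L(a-b)|.
\]
Thus $\ip{La,Lb}=0$. The first choice of $(a,b)$ yields $\ip{\mathbf u,\mathbf h}=0$, and the second then yields $d(x_i,x_j)^2=\mu D_{ij}$. If $\mu=0$, all the variables coincide. If $\mu>0$, then $D\in\Had_{n_0}$.

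Conversely, suppose that points $a_i$ in a Hadamard space $X$ realize $D$. In $X\times\R$, set $x_i=(a_i,0)$ and $x_i'=(a_i,1)$, and give the variables in the terms $\beta$ their intended values. Each quadruple $P(c\pm a),P(c\pm b)$ then spans a flat rhombus. Along its diagonal from $P(c-b)$ to $P(c+b)$, glue a third copy of the triangle forming half of the rhombus, and let $p$ be the new vertex. The distance from $p$ to $P(c\pm a)$ is $2|La|$, so both terms \eqref{eqn:rhombi} vanish. Gluing does not change earlier distances, so after finitely many gluings we have a nonconstant tuple with $Q=0$.

Finally, clear denominators to write $Q=\sum_{k<l}c_{kl}\,d(p_k,p_l)^2$ with integer coefficients. Set $M=1+\max|c_{kl}|$ and $w_{kl}=c_{kl}+M$. Since $Q\ge0$, we have $\lambda(w)\ge M$. The matrices in $\Had_n$ whose entries sum to one form a compact set, by Proposition \ref{prop:re}. Hence $\lambda(w)=M$ exactly when $Q$ vanishes on a nonconstant tuple, that is, exactly when $D\in\Had_{n_0}$.
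\end{proof}

\subsection*{Remaining questions}
Our results concern exact answers. We do not know whether $\lambda(w)$ can be approximated to any prescribed accuracy, or whether the nonstrict inequality $\lambda(w)\ge M$ is decidable. The spaces we construct are singular, so the corresponding questions for Hadamard manifolds are not settled here. Lastly, we have made no attempt to minimize the number of points: the least $n$ for which $\Had_n$ is not semialgebraic lies between $6$ and $51$.

\small
\normalsize

\appendix
\section*{Appendix}

\section{Proof of Proposition \ref{prop:re}}
Define finite sets of formal terms by $\mathcal T_0=\{1,\dots,n\}$ and $\mathcal T_{k+1}=\mathcal T_k\cup\{m(s,t):s,t\in\mathcal T_k\}$. Call a matrix $D$ {\em $k$-consistent} if there is a pseudometric $\delta$ on $\mathcal T_k$ with $\delta(i,j)^2=D_{ij}$ and
\begin{equation}\label{eqn:terms}
\delta(r,m(s,t))^2\le\tfrac12\delta(r,s)^2+\tfrac12\delta(r,t)^2-\tfrac14\delta(s,t)^2
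\end{equation}
whenever $r$ and $m(s,t)$ lie in $\mathcal T_k$. Induction on the terms gives $\delta^2\le\max_{i,j}D_{ij}$. The $k$-consistent matrices therefore form a closed set. For rational $D$, $k$-consistency is decidable by Tarski's theorem on real closed fields. It remains to show that $D\in\Had_n$ if and only if $D$ is $k$-consistent for all $k$.

Necessity follows by interpreting the terms as iterated midpoints. For sufficiency, a diagonal argument gives a pseudometric on $\bigcup_k\mathcal T_k$ satisfying all the conditions. Let $X$ be the completion of the associated metric space. Given $x,y\in X$, choose terms $s_k\to x$ and $t_k\to y$, and set $m_k=m(s_k,t_k)$. Taking $r=s_k$ and $r=t_k$ in \eqref{eqn:terms} shows that $m_k$ is a midpoint of $s_k$ and $t_k$. Taking $r=m_l$ then shows that $(m_k)$ is a Cauchy sequence. Its limit satisfies \eqref{eqn:cn} for all $z\in X$, so $X$ is a Hadamard space \cite{sturm} realizing $D$. \qed

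\section{Proof of Lemma \ref{lem:flat}}
We first show that if $\Delta$ is convex and $\phi$ is isometric on $\Delta\cup\{p\}$, then $\phi$ extends isometrically to $\conv(\Delta\cup\{p\})$. Take $x,x'\in\Delta$, and suppose that $p,x,x'$ are not collinear. All distances from $\phi(p)$ to the geodesic $\phi([x,x'])$ take their Euclidean values. By the first variation formula \cite[II.3.6]{bridson}, the angle at $\phi(x)$ in the triangle $\phi(p),\phi(x),\phi(x')$ equals its comparison angle. The flat triangle lemma \cite[II.2.9]{bridson} says that such a triangle spans an isometric copy of its Euclidean comparison triangle. If $p,x,x'$ are collinear, the same conclusion is immediate. Thus the formula
\[
(1-t)p+tx~\mapsto~(1-t)\phi(p)+t\phi(x)\qquad(x\in\Delta,\ 0\le t\le1)
\]
preserves all distances. In particular, it is well defined, and it gives the extension.

Now let $\phi$ be the given map on $M$, and set $\Delta_i=\conv\{c,c\pm b_1,\dots,c\pm b_i\}$. Suppose that we have an isometric map on $\Delta_i$ that agrees with $\phi$ at these listed points, as is trivially the case for $i=0$. Write $p_\pm=c\pm b_{i+1}$. Since $c$ is in the relative interior of $\Delta_i$, Lemma \ref{lem:max} and the first paragraph extend the map to the pyramid $P=\conv(\Delta_i\cup\{p_+\})$, sending $p_+$ to $\phi(p_+)$.

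The point $\frac12(c+p_+)$ is in the relative interior of $P$. Its image lies at the correct distance from $\phi(p_-)$, because $\phi(c)$ is the midpoint of $\phi(p_-)$ and $\phi(p_+)$. The same two steps therefore extend the map to $\conv(P\cup\{p_-\})=\Delta_{i+1}$.

Having reached $\Delta_k$, we adjoin the remaining points of $M$ one at a time in the same way. The point $c$ stays in the relative interior throughout. \qed

\section{Proof of Lemma \ref{lem:equality}}
The triangle inequality gives
\[
\beta_t(a,m,b)\ge\big((1-t)d(a,m)-t\,d(m,b)\big)^2,
\]
with equality exactly when $m$ lies on the geodesic from $a$ to $b$. The claims about $\beta_t$ follow.

Next, let $m$ be the midpoint of $a$ and $c$, and let $m'$ be the midpoint of $b$ and $e$. Apply \eqref{eqn:cn} to $d(m',m)^2$, and then to $d(a,m')^2$ and $d(c,m')^2$. The result is
\[
4d(m,m')^2\le\Box(a,b,c,e).
\]
Suppose that the right-hand side vanishes. Then $m=m'$, and the inequalities used for $a$ and $c$ are equalities. By symmetry, so are the corresponding inequalities for $b$ and $e$. In terms of $g(x,x')=\frac12\big(d(x,m)^2+d(x',m)^2-d(x,x')^2\big)$, they read
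\[
g(a,b)=-g(a,e)=g(c,e)=-g(c,b).
\]
Choose $\mathbf a,\mathbf b\in\R^2$ with $|\mathbf a|=d(a,m)$, $|\mathbf b|=d(b,m)$ and $\ip{\mathbf a,\mathbf b}=g(a,b)$. The map sending $0,\mathbf a,\mathbf b,-\mathbf a,-\mathbf b$ to $m,a,b,c,e$ is then isometric. Lemma \ref{lem:flat} extends it to the parallelogram spanned by these points. The converse is the parallelogram law. \qed

\end{document}
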